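# Partition function zeros of the Ising model: phase coexistence through the critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** At very low temperatures, Pirogov–Sinai theory writes the Ising partition function on a torus as a sum of two pure-phase terms, and so locates each Lee–Yang zero up to an exponentially small error. We prove this description without any expansion, in every dimension $d\ge2$. It holds on the whole unit circle at every subcritical temperature. At the critical temperature it holds away from $z=1$, and slightly above the critical temperature it holds outside an arc of length $O(\sqrt{\beta_c-\beta})$. In particular, the critical distribution of zeros is absolutely continuous, with a density that is smooth and positive away from $z=1$. The main tool is a random-cluster exploration for complex weights, in which an imaginary field acts as a decrease of the temperature.

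## 1. Introduction

### 1.1 Overview

Lee and Yang [16] proved that the zeros of the ferromagnetic Ising partition function lie on the unit circle. Their theorem does not say where on the circle they lie. Biskup, Borgs, Chayes, Kleinwaks and Kotecký [4, 5] answered this for periodic boundary conditions at sufficiently low temperatures. There the circle is a line of coexistence of two complex phases, and the zeros occur where the two contributions cancel. Their analysis covers many models, but it needs a convergent contour expansion.

For the Ising model the picture is expected to hold much more widely. The limiting distribution of zeros should have a continuous positive density on the whole circle below the critical temperature, and on an arc at and above it. This well-known problem is discussed in [6] and [10, Section 1.3]. Its second half is of a different nature from the first, because the real model then has no ordered phase from which to start.

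Here we establish two-phase coexistence in a region that contains every point of the circle at every $\beta\ge\beta_c$, except the critical point $(\beta,z)=(\beta_c,1)$ itself. The region also extends to $\beta<\beta_c$. Within it we prove exponential mixing of the complex phases, derive the two-term formula on the torus, and locate the individual zeros.

Section 2 states and discusses the results. Section 3 collects the tools, Section 4 develops the exploration, and Section 5 deduces the main theorems.

### 1.2 The model and its partition functions

We consider the nearest-neighbor model on $\mathbb Z^d$, $d\ge2$, with critical inverse temperature $\beta_c$. A configuration is identified with its set $X$ of minus spins, and $\partial X$ is the set of edges with exactly one endpoint in $X$. We put $x=e^{-2\beta}$, $\Lambda_N(o)=o+[-N,N]^d$ and $\Lambda_N=\Lambda_N(0)$.

An external field $h_v$ at the site $v$ enters through the fugacity $z_v=e^{-2h_v}$. For finitely supported $\mathbf z=(z_v)$, write $\mathbf z^X=\prod_{v\in X}z_v$ and
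$$
Z(\mathbf z)=\sum_X\mathbf z^Xx^{|\partial X|},\qquad 
R_o(\mathbf z)=\frac{\sum_{X\ni o}\mathbf z^Xx^{|\partial X|}}{\sum_{X\not\ni o}\mathbf z^Xx^{|\partial X|}} .
$$
This is the model with plus boundary conditions outside the support of $\mathbf z$. Its magnetization at $o$ is $\langle\sigma_o\rangle_{\mathbf z}=(1-R_o)/(1+R_o)$.

On the torus $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$ we set
$$
Z_L^{\rm per}(z)=\sum_{X\subset\mathbb T_L}z^{|X|}x^{|\partial X|},
$$
and we let $\mu_L$ be the empirical distribution of the $L^d$ zeros of this polynomial.

## 2. Assumptions and results

### 2.1 Assumptions

Let $c_*=c_*(d)\in(0,\beta_c/2]$ be the constant provided by Lemma 4.2.

**Assumption H.** The numbers $\beta>0$ and $\kappa\in[\frac12,1]$ satisfy $\beta+c_*(1-\kappa)>\beta_c$.

We then write
$$
\delta=c_*(1-\kappa),\qquad \mathcal Z=\{z:|z|\le1,\ \operatorname{Re}z\le\kappa\},\qquad \mathcal I=\{\theta\in[0,2\pi]:e^{i\theta}\in\mathcal Z\}.
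$$
If $\beta>\beta_c$ we always take $\kappa=1$, so that $\mathcal Z$ is the closed unit disc. If $\beta=\beta_c$, every $\kappa<1$ is allowed. Unless stated otherwise, $c$ and $C$ are positive constants depending on $d,\beta,\kappa$, and they may change from line to line.

### 2.2 Main results

The first theorem constructs the complex plus phase.

**Theorem A.** *Under Assumption H there is $\rho<1$ such that the following holds for all finitely supported $\mathbf z,\mathbf z':\mathbb Z^d\to\mathcal Z$ and all sites $o$.*

1. *$Z(\mathbf z)\ne0$ and $|R_o(\mathbf z)|\le\rho$.*
2. *If $\mathbf z=\mathbf z'$ on $\Lambda_N(o)$, then $|R_o(\mathbf z)-R_o(\mathbf z')|\le Ce^{-cN}$. Moreover $|\langle\sigma_o;\sigma_v\rangle_{\mathbf z}|\le Ce^{-c|o-v|}$.*
3. *The limit $m(z)=\lim_N\langle\sigma_0\rangle_{z1_{\Lambda_N}}$ exists uniformly on $\mathcal Z$, and $\operatorname{Re}m\ge(1-\rho)/(1+\rho)$. The function $\theta\mapsto m(e^{i\theta})$ is $C^\infty$ on $\mathcal I$.*

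The free energy of this phase and the associated counting function are given by
$$
\log\zeta(z)=\int_0^z\frac{1-m(u)}{2u}\,du,\qquad 
\nu(\theta)=\frac\theta{2\pi}-\frac1\pi\operatorname{Im}\log\zeta(e^{i\theta}).
$$
Thus $\nu'(\theta)=\operatorname{Re}m(e^{i\theta})/2\pi$ is smooth and positive on $\mathcal I$.

**Theorem B.** *Under Assumption H, for all large $L$ and all $z\in\mathcal Z$ with $|z|=1$,*
$$
\Bigl|Z_L^{\rm per}(z)-\zeta(z)^{L^d}-\bigl(z\,\overline{\zeta(z)}\bigr)^{L^d}\Bigr|\le e^{-cL}|\zeta(z)|^{L^d}.
$$

**Theorem C.** *Under Assumption H, consider the equation*
$$
L^d\nu(\theta)\in\mathbb Z+\tfrac12,\qquad\theta\in\mathcal I.\tag{2.1}
$$
*If $\kappa<1$, ignore zeros and solutions within $1/L$ of the ends of $\mathcal I$ in the hypotheses below. For large $L$, each zero $e^{i\theta}$ of $Z_L^{\rm per}$ with $\theta\in\mathcal I$ is simple, and $\theta$ is within $e^{-cL}$ of a solution. Each solution has exactly one zero within this distance. Consequently:*

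1. *If $\beta>\beta_c$, the arguments $0<\theta_1<\dots<\theta_{L^d}<2\pi$ of the zeros satisfy*
$$\bigl|\theta_k-\nu^{-1}\bigl((k-\tfrac12)L^{-d}\bigr)\bigr|\le e^{-cL}\quad\text{for all }k.$$
2. *If $\beta=\beta_c$, then $\mu_L$ converges to an absolutely continuous measure, whose density is $C^\infty$ and strictly positive on $(0,2\pi)$.*
3. *If $\beta_c-c_*/2<\beta<\beta_c$, the limiting distribution of zeros has a strictly positive $C^\infty$ density on the arc $1-\cos\theta>(\beta_c-\beta)/c_*$.*

### 2.3 Discussion

Theorem B and equation (2.1) are the Ising case of the conclusions of [4, 5], which were obtained there for large $\beta$, following the finite-size theory of [9]. At zero field and $\beta>\beta_c$, exponential decay of truncated correlations in $d\ge3$ is due to Duminil-Copin, Goswami and Raoufi [12].

For $\beta\le\beta_c$, Theorem A shows that an imaginary field creates order. Indeed, on the circle the minus phase has magnetization $-\overline m$, which differs from $m$.

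Some restriction on $z$ is necessary when $\beta<\beta_c$, since a neighborhood of $z=1$ is then free of zeros [14, 17]; see [8] for its size in the plane. We do not reach the edge of this gap, and we do not treat high temperatures. Continuity of the critical density at $z=1$ also remains open.

Several ideas in the proofs are borrowed:

- Replacing a field at one vertex by a mixture of a pinned and an unpinned vertex is modeled on the induction of Ding, Song and Sun [11] for real fields.
- Lemma 4.2 is an enhancement argument in the spirit of Aizenman and Grimmett [2].
- Growth from seeds, box by box, goes back to [3].
- Penrose and Lebowitz [15] deduced exponential decay for $|z|<1$ from an order of vanishing in the fugacity. We have to create the room for such an argument on $|z|=1$.
- The torus argument uses Ruelle's description [19] of the interior of the class of Lee–Yang polynomials.

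## 3. Stable weights and coarse graining

### 3.1 Stable weights

A *weight* on a finite set $\mathbb V$ is a complex function $F$ of $X\subset\mathbb V$. Let $\pi_S(X)=1\{X\cap S=\emptyset\}$; multiplying by $\pi_S$ *pins* $S$. Let $w^{[v]}$ be the weight equal to $w$ if $v\in X$ and to $1$ otherwise. Put
$$
Z[F]=\sum_XF(X),\qquad R_v[F]=\frac{Z[F]}{Z[F\pi_v]}-1,\qquad F^*(X)=\overline{F(\mathbb V\setminus X)}.
$$

Call $F$ *stable* if $\sum_XF(X)\mathbf u^X$ has no zero in the open unit polydisc, and *strictly stable* if it has none in the closed one. We use two results from [19, Proposition 2(c) and Theorem 3].

**(S1)** A pointwise product of stable weights is stable. It is strictly stable if one factor is strictly stable on $\mathbb V$.

**(S2)** If $F^*=F$ and $F\pi_v$ is stable for some $v$, then $F$ is stable.

A stable weight on a subset of $\mathbb V$ is also stable on $\mathbb V$. Pinnings, ferromagnetic edge factors and the weights $w^{[v]}$ with $|w|\le1$ are stable. The weight $\mathbf z^X$ is strictly stable if all $|z_v|<1$.

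If $F$ is strictly stable, then $Z[F\pi_S]\ne0$ and $|R_v[F]|\le1$. By continuity, every stable $F$ satisfies
$$
|Z[F]|\le2|Z[F\pi_v]|.\tag{3.1}
$$

Put $x_0=x^{2^{-d-1}}$. For a vertex set $H$, let $J_H(X)$ be $x_0$ raised to the number of edges of $\partial X$ with both endpoints in $H$.

**Lemma 3.1.** *Let $H$ be finite and connected. There are $r>1$ and $\alpha_0\in(0,1)$ such that:*

1. *$J_H\pi_v\prod_{u\in H}t_u^{[u]}$ is stable whenever $v\in H$ and all $|t_u|\le r$.*
2. *If $0<|\alpha|\le\alpha_0$ and $M_\alpha=\alpha\pi_H+\bar\alpha\pi_H^*$, then $M_\alpha$ and $(1-M_\alpha)J_H$ are stable.*

*Proof.* We first check that $J_H\pi_v$ is strictly stable on $H$. By (S1) it suffices to keep the edges of a spanning tree rooted at $v$. Summing out a leaf of fugacity $w$, $|w|\le1$, gives a factor $1+x_0w\neq0$. It also multiplies the fugacity of the parent by $(x_0+w)/(1+x_0w)$, which has modulus at most one. Induction on the tree proves the claim.

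Strict stability is an open condition. This gives (1) and, by (S2), the stability of $(1-M_\alpha)J_H$. The polynomial of $M_\alpha$ is $\alpha+\bar\alpha\mathbf u^H$, which has no zero in the open polydisc. ∎

The next identity is the elementary step of the exploration. Define
$$\lambda(\tilde x,b)=\frac{\tilde x(1+b)}{1+\tilde xb}.$$

**Lemma 3.2.** *Let $G$ be strictly stable, $o,v\in\mathbb V$ and $\tilde x\in(0,1)$. Suppose that $b'=R_v[G\pi_o]$ satisfies $|b'|\le b\le1$. Put*
$$
\lambda=\lambda(\tilde x,b),\qquad w=\frac{\tilde x}{\lambda-(1-\lambda)\tilde xb'} .
$$
*Then $|w|\le1$ and*
$$
R_o[\tilde x^{[v]}G]=\lambda R_o[w^{[v]}G]+(1-\lambda)R_o[\pi_vG].
$$

*Proof.* The bound on $w$ follows from $\lambda-(1-\lambda)\tilde xb=\tilde x$. Next,
$$\tilde x^{[v]}G=(\tilde x/w)\,w^{[v]}G+(1-\tilde x/w)\,\pi_vG.$$
The first term carries the fraction $(\tilde x/w+\tilde xb')/(1+\tilde xb')=\lambda$ of $Z[\tilde x^{[v]}G\pi_o]$. Sum the identity over $X$ and divide by this quantity. ∎

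Note that $\lambda$ is a probability that does not depend on $G$, while $w$ depends holomorphically on $G$.

### 3.2 Sparse bad sets

Let $\mathbb B\subset\mathbb Z^d$ be a box whose sides have at least $n$ sites. Connectivity refers to nearest neighbors, and $*$-connectivity to $\ell^\infty$-distance one. We use two facts.

**(G1)** If $U\subset\mathbb B$ is connected, the part of its outer boundary in any one component of $\mathbb B\setminus U$ is $*$-connected [20, Lemma 2].

**(G2)** If all sides of a sub-box are shorter than those of $\mathbb B$, its complement in $\mathbb B$ is connected.

Suppose that sites are declared *good* or *bad* at random, and that any $j$ given sites are all bad with probability at most $\eta^j$. A site is *covered* if it lies in the bounding box of a bad $*$-cluster.

**Lemma 3.3.**

1. *If all bad $*$-clusters have fewer than $n$ sites, any two uncovered sites are joined by a good path.*
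2. *Let $\varepsilon\in(0,1)$ and let $\eta\le\eta(\varepsilon,d)$. A bad $*$-cluster with at least $j$ sites exists with probability at most $|\mathbb B|\varepsilon^j$. Any $j$ given sites on an axis-parallel line are all covered with probability at most $\varepsilon^j$.*

*Proof.* (1) Otherwise, (G1) applied to the good cluster of one site gives a $*$-connected bad set separating the two sites. Neither lies in its bounding box, which contradicts (G2).

(2) At most $C_d^i$ $*$-connected sets of size $i$ have a given site in their bounding box. This gives the first bound. For the second, take a minimal family of clusters covering the $j$ sites. Each member covers a site of its own, and the sizes add up to at least $j$. So the probability is at most
$$(\varepsilon/2)^j\Bigl(1+\sum_{i\ge1}(2C_d\eta/\varepsilon)^i\Bigr)^j\le\varepsilon^j.\qquad∎$$

### 3.3 The reference measure

Let $D\subset E$ be finite sets of edges and let $S$ be a set of vertices. Put $\beta_e=\beta+\delta$ on $D$ and $\beta_e=\beta$ on $E\setminus D$. The random-cluster measure on $\{0,1\}^E$ with $S$ wired is
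$$
\phi^D_{E,S}(\omega)\propto2^{\#\{\text{clusters disjoint from }S\}}\prod_{e\text{ open}}(e^{2\beta_e}-1).
$$
It has the FKG, domain Markov and finite energy properties, and it increases with $D$, $E$ and $S$ [13]. Connections always refer to open paths, not to the wiring.

Write $b^D(E,S,v)=\phi^D_{E,S\cup v}(S\nleftrightarrow v)$. By the Edwards–Sokal coupling, this is the ratio $R_v$ for the zero-field Ising model on $E$ with $S$ pinned. Hence, for $e=\{s,v\}\in E\setminus D$ with $s\in S$,
$$
\phi^D_{E,S}(e\text{ closed})=\lambda\bigl(x,b^D(E\setminus e,S,v)\bigr).\tag{3.2}
$$

A vertex is *full* in $E$ if all its $2d$ edges belong to $E$. The *diamond* centered at $v$ has as *inner vertices* those at $\ell^1$-distance at most $2$ from $v$, and as *terminals* those at distance $3$. Its edges are the edges with an inner endpoint. It is *intact* if all of them are in $E$. Let $D(E)$ be the union of the edge sets of the intact diamonds.

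For a box $B$, let $E_B$ be the set of edges with an endpoint in the interior of $B$. A *patch* is a $(d-1)$-dimensional cube of side $K$ in the relative interior of a face of $B$.

**Lemma 3.4.** *Suppose that $\beta+\delta>\beta_c$, and let $\eta'>0$. If $K$ is large, $\ell\ge2K$, and $B$ has sides in $[\ell,2\ell]$, then any two patches $Q,Q'$ satisfy*
$$\phi^{D(E_B)}_{E_B,\emptyset}(Q\nleftrightarrow Q')\le\eta'.$$

*Proof.* Call $\Lambda_k$ good if the configuration inside it has a cluster touching all faces and no other cluster of diameter at least $k$. Under the random-cluster measure on $\Lambda_{2k}$ at any coupling above $\beta_c$, the probability of this event tends to one as $k\to\infty$, uniformly in the boundary condition. For $d\ge3$ this is the theorem of Pisztora [18] and Bodineau [7], as stated in [12, Section 3.1]. For $d=2$ it follows by duality from exponential decay below $\beta_c$ [1].

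Consider the blocks $\Lambda_k(ki)$ for which $\Lambda_{2k+4}(ki)\subset B$. For a large fixed $k$, Lemma 3.3 applies to them with $\varepsilon=1/16$. Crossing clusters of adjacent good blocks intersect.

In the layer of blocks nearest to $Q$, choose $j\ge cK/k$ blocks on a line whose projections to the face are disjoint and contained in $Q$. Do the same for $Q'$. By Lemma 3.3, with probability tending to one as $K\to\infty$, a single open cluster crosses at least half of the blocks in each family.

For each such block, a straight path of length at most $Ck$ leads from this cluster to the patch. These paths are disjoint within each family and use no edge of any block. By finite energy, one path in each family is open with probability tending to one. ∎

## 4. Exploration in a complex field

### 4.1 An enhanced exploration

We first define a Markov chain that involves no complex numbers. Fix a vertex $o$. A *state* is a pair $(E,S)$ such that no vertex of $S\cup o$ is full in $E$.

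Let $e=\{s,v\}\in E\setminus D$ with $s\in S$ and $v\notin S$. To *test $e$ relative to $D$*, declare it open with probability $\phi^D_{E,S\cup o}(e\text{ open})$. Then delete $e$ from $E$, and add $v$ to $S$ if $e$ was open.

The field will be used only through the function
$$
f(z)=\frac{x+x^{2d-1}z}{1+x^{2d}z},\qquad x_*=\max_{z\in\mathcal Z}|f(z)| .
$$
We have $1-|f(z)|^2=(1-x^2)(1-x^{4d-2}|z|^2)/|1+x^{2d}z|^2$. Therefore
$$
f(1)-x_*\ge c(1-\kappa),\tag{4.1}
$$
where $c$ depends only on $d$ when $\beta\in[\beta_c/2,\beta_c]$.

**Lemma 4.1.** *Let $s\ne u$ be terminals of the diamond centered at $0$. There is a path $u,q,y$ to a neighbor $y$ of $0$, and a tree with the following properties. Its vertices are $s$ and some inner vertices other than $0,q,y$, and it contains every neighbor of $0$ except $y$.*

We call this tree the *route* for $(s,u)$.

*Proof.* Regard $s$ and $u$ as multisets of three signed unit vectors. Choose $y$ that occurs more often in $u$ than in $s$, and $y'$ that occurs more often in $s$ than in $u$. Choose two-element submultisets $q\ni y$ of $u$ and $q'\ni y'$ of $s$, taking $q=2y$ if possible. Then $q\ne q'$.

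The unit vectors other than $y$, together with the sums of orthogonal pairs of them, form a connected set that avoids $0,q,y$. Add $q'$ and $s$, and take a spanning tree. ∎

One step of the chain from $(E,S)$ is as follows. Pick, by a fixed rule, an edge $e\in E$ from some $s\in S$ to a vertex outside $S$. Stop if there is none. If $e\notin D(E)$, test $e$ relative to $D(E)$.

Otherwise $e$ belongs to an intact diamond $\Diamond$, and $s$ is one of its terminals. Let $\Omega$ be the union of the edge sets of the intact diamonds sharing an edge with $\Diamond$, and put $D'=D(E)\setminus\Omega$. Then proceed as follows.

- Choose a terminal $u\ne s$ of $\Diamond$ uniformly at random.
- Test the edges of the route for $(s,u)$ relative to $D'$, moving away from $s$. End the step at the first closed edge.
- If all are open, we are in a state $(E_1,S_1)$ where all neighbors of the center, except $y$, are in $S_1$. Delete the edges at the center and add the center to $S_1$, obtaining $(E_2,S_2)$. Finally, add $y$ with probability $1-\lambda(x_*,b)$, where $b=b^{D'}(E_2,S_2\cup o,y)$.

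Each step removes an edge, so the chain stops.

**Lemma 4.2.** *There is $c_*=c_*(d)\in(0,\beta_c/2]$ such that the following holds under Assumption H. Let $T$ be a set of vertices that are not full in $E$. The chain started at $(E,S)$ ends with a set disjoint from $T$ with probability at most $\phi^{D(E)}_{E,S\cup o}(S\nleftrightarrow T)$.*

*Proof.* Put $p^D(E,S)=\phi^D_{E,S\cup o}(S\nleftrightarrow T)$. When the chain stops, this is the indicator of $S\cap T=\emptyset$. So it suffices to show that $p^{D(E)}(E,S)$ is a supermartingale.

A test relative to $D$ preserves the mean of $p^D$. Deleting an edge outside $D(E)$ does not change $D(E)$. Hence only diamond steps need attention. After such a step the new set $D(\cdot)$ contains $D'$, so it is enough to bound the mean of $p^{D'}$.

Let $A$ be the vertex set of $\Omega$. For $A'\subset A$ put
$$h(A')=p^{D'}(E\setminus\Omega,S)-p^{D'}(E\setminus\Omega,S\cup A')\ge0.$$
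If $\kappa=1$, the loss below is zero and the gain is nonnegative. Otherwise $\beta\in[\beta_c/2,\beta_c]$, and all constants in this proof depend only on $d$.

*The loss.* Condition on the configuration in $\Omega$. The conditional probability of $S\nleftrightarrow T$ is decreasing in this configuration and does not depend on the couplings in $\Omega$. Since $\Omega$ is connected and contains $s$, its oscillation is $h(A)$. Lowering the couplings in $\Omega$ by $\delta$ changes the law of the configuration by at most $C\delta$ in total variation. Thus
$$
p^{D'}(E,S)\le p^{D(E)}(E,S)+C\delta\,h(A).\tag{4.2}
$$

*Reduction to one vertex.* We claim that
$$
h(A)\le2^{|A|+1}\sum_{a\in A}h(a).\tag{4.3}
$$
Let $\phi=\phi^{D'}_{E\setminus\Omega,S\cup o}$ and $\mathcal A=\{S\leftrightarrow T\}$. Let $\mathcal C$ be the set of vertices connected to $S\cup o$, and let $k_{A'}$ count the clusters outside $\mathcal C$ that meet $A'$. Wiring $A'$ tilts $\phi$ by $2^{-k_{A'}}$, so
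$$
\phi(2^{-k_{A'}})\,h(A')=\operatorname{Cov}(1_{\mathcal A},2^{-k_{A'}})+\phi\bigl(2^{-k_{A'}};\,\mathcal A^c,\,A'\leftrightarrow T\bigr).\tag{4.4}
$$
For a single vertex, $2^{-k_a}=(1+1_{a\in\mathcal C})/2$. Hence
$$2h(a)\ge\operatorname{Cov}(1_{\mathcal A},1_{a\in\mathcal C})+\phi(\mathcal A^c,\,a\leftrightarrow T).$$

The edges touching $\mathcal C$ determine $\mathcal A$. Given them, the remaining edges have the free measure on the complement of $\mathcal C$. So the conditional mean $\psi(\mathcal C)\in[0,1]$ of $2^{-k_A}$ decreases when $\mathcal C$ grows with $\mathcal C\cap A$ fixed. It follows that $|\mathcal C\cap A|-\psi(\mathcal C)$ is increasing. By FKG,
$$\operatorname{Cov}(1_{\mathcal A},2^{-k_A})\le\sum_{a\in A}\operatorname{Cov}(1_{\mathcal A},1_{a\in\mathcal C}).$$
A union bound on the last term of (4.4) now gives (4.3).

*The gain.* In the state $(E_1,S_1)$, the edges at the center act, by the series and parallel laws, as one edge from $S_1$ to $y$ with $e^{-2\beta_e}=f(1)$. The last transition would therefore preserve the mean of $p^{D'}$ if $x_*$ were replaced by $f(1)$. Since $\partial\lambda/\partial\tilde x\ge\frac12$, (4.1) shows that it lowers the mean by at least
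$$
c(1-\kappa)\bigl[p^{D'}(E_2,S_2)-p^{D'}(E_2,S_2\cup y)\bigr].\tag{4.5}
$$

Fix $a\in A$ with $h(a)>0$. Then $a\notin S$, and $a$ is not inner in any of the diamonds forming $\Omega$. If $a$ is a terminal of $\Diamond$, put $u=a$. Otherwise $a$ is a terminal of an intact diamond $\Diamond'$ sharing an edge with $\Diamond$. In that case walk from $a$ through inner vertices of $\Diamond'$ until first meeting a vertex $u$ of $\Diamond$. In both cases $u$ is a terminal of $\Diamond$ other than $s$. With probability at least $c$, the step chooses this $u$ and the whole route is open.

Let $\xi$ be the configuration on $\Omega\cap E_2$ in which only the path $a,\dots,u,q,y$ is open. Adding $y$ to $S_2$ increases the law of the configuration on $\Omega\cap E_2$. It also lowers the conditional probability of disconnection from $T$, given any such configuration. Given $\xi$, it lowers it by exactly $h(a)$. By finite energy, the bracket in (4.5) is at least $c\,h(a)$.

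The mean gain is thus at least $c(1-\kappa)\max_ah(a)$. By (4.2) and (4.3), it covers the loss when $\delta=c_*(1-\kappa)$ with $c_*$ small. ∎

We now transfer the chain to complex weights. A weight is of *type $(E,S)$* if it has the form
$$
F=\Psi\,\pi_S\,x^{|\partial X\cap E|}\prod_{v\text{ full in }E}z_v^{[v]},
$$
where $z_v\in\mathcal Z$, $|z_v|<1$, and $\Psi$ is a strictly stable weight on the set of vertices that are not full.

**Proposition 4.3.** *Let $(E,S)$ be a state and let $F$ be of type $(E,S)$. Then*
$$|R_o[F]|\le b^{D(E)}(E,S,o).\tag{4.6}$$
*Moreover, $F$ can be updated along the chain so that its type is the current state and $R_o[F]$ is a martingale.*

*Proof.* We use induction on $|E|$, for all $S$ and $o$ at once.

Consider a test of $e=\{s,v\}$ relative to $D$ in a state $(E',S')$. The current weight is $x^{[v]}G$, with $G$ of type $(E'\setminus e,S')$. The vertex $v$ is not full in $E'\setminus e$, and $D\subset D(E'\setminus e)$. The induction hypothesis therefore gives
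$$|R_v[G\pi_o]|\le b^D(E'\setminus e,S'\cup o,v).$$
Apply Lemma 3.2, and pass to $w^{[v]}G$ if $e$ is closed and to $\pi_vG$ if it is open. By (3.2), the probabilities agree with those of the chain.

In the last transition of a diamond step, the center $v$ is still full, and its neighbors other than $y$ are pinned. Multiply the current weight by
$$\pi_v\,\bigl(f(z_v)/x\bigr)^{[y]}.\tag{4.7}$$
After summation over the spin at $v$, this changes the weight only by a nonzero constant factor. So $R_o$ is unchanged. Since $|f(z_v)|\le x_*$, the new weight is $x_*^{[y]}G$ with $G$ of type $(E_2,S_2)$. Lemma 3.2 applies as before.

When the chain stops, $R_o=0$ if $o$ has been pinned, and $|R_o|\le1$ otherwise. Lemma 4.2 with $T=\{o\}$ gives (4.6). This also covers the case in which the chain stops at once. ∎

Let $\mathbb H=\{v:v_d=0\}$.

**Corollary 4.4.** *There is $\rho<1$ with the following property. Let $\mathbf z:\mathbb Z^d\to\mathcal Z$ be finitely supported. Let $W$ be a weight on a finite set $H\subset\mathbb H$ such that $WJ_H$ is stable. Then $F=W\mathbf z^Xx^{|\partial X|}$ satisfies $Z[F]\ne0$ and $|R_o[F]|\le\rho$ for every $o$. In particular,*
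$$|Z[F\pi_o]|\le(1-\rho)^{-1}|Z[F]|.\tag{4.8}$$

*Proof.* Suppose first that all $|z_v|<1$. Take a large cube $B$ whose interior misses $\mathbb H$, with one face centered at $o$ and with $\mathbf z=0$ on a patch $Q'$ of the opposite face. Then $F$ is of type $(E_B,Q')$.

By Lemma 3.4 with $\eta'=\frac12$ and finite energy, $o$ is connected to $Q'$ with probability at least some constant $1-\rho>0$. So (4.6) gives $|Z[F]-Z[F\pi_o]|\le\rho|Z[F\pi_o]|$.

This inequality extends to $|z_v|\le1$ by continuity and implies (4.8). Pinning all vertices in turn shows that $Z[F]\ne0$, because $F(\emptyset)\ne0$. ∎

### 4.2 Examining a box

The constants are fixed in the following order. With $\rho$ from Corollary 4.4, put $\varepsilon=(1-\rho)^2/64$. Take $\eta\le\eta(\varepsilon,d)$, small enough also for the path count in Proposition 4.5. Take $K$ from Lemma 3.4 with $\eta'=\eta/8d$. Finally take $\ell$ large.

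Let $N=\lfloor L/100\rfloor$ and $\Delta=\Lambda_{10N}$. Cut $\mathbb T_L$ by coordinate hyperplanes, including $\mathbb H$, into closed boxes with sides in $[\ell,2\ell]$. These boxes are the sites of a coarse torus. Take the boxes in $\Delta$ of one row along the first axis, and choose a patch on the face in $\mathbb H$ of each. We call these patches *cells*.

A weight $W$ on the union of the cells is *admissible* if $W\prod_{Q\text{ cell}}J_Q$ is stable.

Let $\partial B$ be the union of the faces of $B$. An edge lies in at most $2^{d-1}$ such sets. So from the factors of the edges in the cutting hyperplanes we can set aside one copy of $J_Q$ for each cell and two copies of $J_{\partial B}$ for each box. What remains is ferromagnetic.

Consider $W\mathbf z^Xx^{|\partial X|}$ with $W$ admissible, $z_v\in\mathcal Z$ and $|z_v|<1$. Suppose that a patch $Q$ of a box $B\not\ni o$ is pinned. The weight is then of type $(E_B,Q)$, and we can *examine* $B$ in two stages.

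1. Run the chain from $(E_B,Q)$, updating the weight by Proposition 4.3.
2. On each face fix $j=\lfloor\ell/2K\rfloor$ disjoint patches. For each of them that contains a vertex of the final set of the chain, follow a spanning tree of the patch from this vertex. Try to pin each new vertex by Lemma 3.2 with $\tilde x=x_0$ and $b=1$, using the edge factor from the first copy of $J_{\partial B}$. Abandon the patch at the first failed attempt.

The box *succeeds* if every face now has a pinned patch, and *fails* otherwise.

By Lemmas 3.4 and 4.2, stage 1 reaches each patch with probability at least $1-\eta'$. So it reaches half of the patches on a face with probability at least $1-2\eta'$. Each is then completed with probability at least some $p_K>0$. The failure probability is at most
$$2d\bigl(2\eta'+(1-p_K)^{j/2}\bigr)\le\eta$$
once $\ell$ is large.

An examination changes the weight only in $B$ and leaves a product of stable factors. Hence any unexamined neighbor of a successful box can be examined next. Throughout, $R_o$ is a martingale bounded by one, and the law of the outcomes does not depend on the weight.

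Generate each examination from an independent uniform variable attached to the box, in such a way that failure requires this variable to be at most $\eta$. Call the box *bad* in that case. Boxes are then bad independently with probability $\eta$, and every failed box is bad.

### 4.3 Exponential mixing

**Proposition 4.5.** *Let $o\in\mathbb T_L$, and let $W$ be admissible and independent of the spins in $\Lambda_N(o)$. Let $\mathbf z,\mathbf z'$ take values in $\mathcal Z\cap\{|z|<1\}$ and agree on $\Lambda_N(o)$. Suppose that both vanish on the same $k$ cells outside $\Lambda_N(o)$. Then*
$$
\bigl|R_o[W\mathbf z^Xx^{|\partial X|}]-R_o[W\mathbf z'^Xx^{|\partial X|}]\bigr|\le2\varepsilon^k+Ce^{-cL}.
$$

*Proof.* We run the same examinations, with the same outcomes, on both weights. Put the origin of the coarse torus at a box containing $o$. Let $\mathbb B_j$ be the coarse cube of radius $j$, and put $n=\lfloor N/8\ell\rfloor$ and $M=\lfloor n/4\rfloor$. The boxes of $\mathbb B_{3n}$ lie in $\Lambda_N(o)$. We refer to $\mathbb B_{3n}\setminus\mathbb B_{2n-1}$ as the annulus.

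*Step 1: nested surfaces.* Examine the boxes of the $k$ cells. Continue to examine neighbors of successful boxes, outside $\mathbb B_{2n-1}$, for as long as possible.

Apply Lemma 3.3 to the coarse torus, cut open away from $\Delta$ and $\Lambda_N(o)$. Except with probability $\varepsilon^k+Ce^{-cL}$, the annulus now contains a path of successful sites of diameter at least $n$. Let $\mathbb A$ be such a path, and abort if there is none.

Put $U_0=\mathbb B_{3n}$. In round $i=1,\dots,M$, repeatedly add to $\mathbb A$ a site of $U_{i-1}\setminus\mathbb A$ that has a successful neighbor in $\mathbb A$ and satisfies one of these conditions:

- **(a)** it lies in the annulus (for $i=1$), or is adjacent to $\partial U_{i-1}$ (for $i\ge2$);
- **(b)** it is within $\ell^\infty$-distance $2$ of a failed site of $\mathbb A$.

Each added site is examined, unless this was done before. Abort if a site of $\mathbb B_n$ is about to be added. When no site qualifies, let $U_i$ be the component of the origin in $\mathbb B_{3n}\setminus\mathbb A$, and let $\partial U_i\subset\mathbb A$ be its outer boundary in $\mathbb B_{3n}$.

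Since $\mathbb A$ is connected, so is $\mathbb B_{3n}\setminus U_i$. By (G1), $\partial U_i$ is $*$-connected. If it contained both successful and failed sites, it would contain a $*$-adjacent pair of them, and (b) would apply to a site of $U_i$. So its sites are all successful or all failed. Abort in the latter case.

That case has probability at most $Ce^{-cL}$. Indeed, $\partial U_i$ separates $\mathbb B_n$ from the initial path, so by (G2) it has at least $n$ sites. Lemma 3.3(2) then applies.

Next suppose that a site of $\mathbb B_n$ is about to be added. Each site added outside the annulus has a parent that was added earlier: a neighbor in $\partial U_{i-1}$ under (a), or a failed site under (b). Following parents back to the annulus takes at least $n/2$ steps, each of length at most $2$. Fewer than $M$ of them use (a), because each such step leads to an earlier round. So there is a self-avoiding sequence of $\lceil n/2\rceil$ sites, with steps of length at most $2$, of which at least $n/4$ are bad. This has probability at most
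$$(6n+1)^d(2\cdot5^d)^{\lceil n/2\rceil}\eta^{n/4}\le Ce^{-cL}.$$

Assume from now on that we do not abort. Condition (a) and connectedness of the annulus give $U_1\subset\mathbb B_{2n-1}$. Condition (a) also gives $\partial U_{i+1}\subset U_i$. Hence $\partial U_1,\dots,\partial U_M$ are disjoint.

*Step 2: a complex parameter.* Fix all the outcomes. Let $H_i$ be the union of the boxes in $U_i$. Let $\Sigma_i$ consist of the vertices of $H_i$ that also lie in a box outside $U_i$. The boxes containing a given vertex form a connected set, so each vertex of $\Sigma_i$ lies on $\partial B$ for some $B\in\partial U_i$. Assign it to one such box.

Repeat the updates with the same outcomes, but multiply both weights by $t^{|X\cap\Sigma_i|}$ at the end of round $i$. Each $B\in\partial U_i$ has a pinned vertex on $\partial B$, and its second copy of $J_{\partial B}$ is unused. By Lemma 3.1(1), this copy absorbs the factors $t$ assigned to $B$ whenever $|t|<r$, where $r=r(\ell)>1$.

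All later updates are therefore legitimate. We obtain strictly stable weights $F_t,F_t'$ that are holomorphic in $|t|<r$. At $t=1$ they are the weights of Step 1.

*Step 3: order of contact.* For $Y\subset H$, define the normalized marginal
$$g_H(Y)=\frac1{Z[F_t\pi_H]}\sum_{X:\,X\cap H=Y}F_t(X),$$
and define $g_H'$ similarly. We claim that $g_{H_i}-g'_{H_i}=O(t^i)$ as $t\to0$, after the insertion that ends round $i$.

Just before this insertion the difference is $O(t^{i-1})$. This is trivial for $i=1$. For $i\ge2$, every update in round $i$ multiplies the weight by a function of $X\cap H_{i-1}$. That function is either common to both weights, as in (4.7), or computed by Lemma 3.2 as a rational function of $g_{H_{i-1}}$. No denominator vanishes at $t=0$. So the order of contact is preserved, and it is also preserved on passing to $H_i\subset H_{i-1}$.

No factor involving $H_i\setminus\Sigma_i$ has yet been changed. These factors are the same for both weights and depend only on spins in $H_i$. Hence
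$$g_{H_i}(Y)=\chi(Y)\,g_{H_i}(Y\cap\Sigma_i),$$
where $\chi$ is common to both weights and independent of $t$. If $Y\cap\Sigma_i=\emptyset$, the two marginals are equal. Otherwise the insertion supplies another factor $t$. This proves the claim.

After round $M$, the function $R_o[F_t]-R_o[F_t']$ is holomorphic in $|t|<r$, is bounded by $2$, and vanishes to order $M$ at zero. By the Schwarz lemma, its modulus at $t=1$ is at most $2r^{-M}$. Average over the outcomes, using the martingale property and the bound $2$ on aborted runs. ∎

### 4.4 Torus partition functions

Let $\Lambda$ be the interior of a rectangular union of boxes, with $\Lambda_{12N}\subset\Lambda\subset\Lambda_{13N}$. For $z\in\mathcal Z$ and a weight $W$ on the cells, consider the sum of $W(X)z^{|X|}x^{|\partial X|}$. Denote it by

- $Z_L[W]$ when it runs over all $X\subset\mathbb T_L$;
- $Z^+[W]$ when it runs over $X\subset\Lambda$;
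- $Z^-[W]$ when it runs over $X\supset\mathbb T_L\setminus\Lambda$.

Corollary 4.4 applies to $Z^+[W]$ for admissible $W$.

List the vertices of $\mathbb T_L\setminus\Lambda$ as $o_1,o_2,\dots$. Let $\mathbf z_j$ equal $z$ on $\Lambda_N(o_j)\setminus\{o_1,\dots,o_{j-1}\}$ and zero elsewhere. Put
$$\Gamma=\prod_j\bigl(1+R_{o_j}(\mathbf z_j)\bigr).$$

We first show that pinning many cells selects one phase.

**Lemma 4.6.** *Let $W$ be admissible, and suppose it vanishes unless $X$ avoids $k\ge\sqrt L$ given cells. Then, for large $L$,*
$$
|Z_L[W]-\Gamma Z^+[W]|+|\Gamma Z^-[W]|\le CL^d(\varepsilon^k+e^{-cL})\,|\Gamma Z^+[W]|.
$$

*Proof.* By continuity we may assume $|z|<1$. Pinning $o_1,o_2,\dots$ in turn writes $Z_L[W]/Z^+[W]$ as a product of factors $1+R_{o_j}$. By Proposition 4.5, each differs from the corresponding factor of $\Gamma$ by at most $2\varepsilon^k+Ce^{-cL}$. The latter factors have modulus at least $1-\rho$. This bounds the first term.

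For the second, multiply the torus weight by the stable indicator that all spins outside $\Lambda$ agree. For $o$ far from $\Lambda$, the resulting ratio $R_o$ equals $Z^-[W]/Z^+[W]$. Examine the boxes of $\Lambda$, starting from the $k$ cells. Once a box with a face outside $\Lambda$ succeeds, $R_o=0$. By Lemma 3.3, this happens except with probability $\varepsilon^k+Ce^{-cL}$. ∎

To remove the pinning, we decompose the constant weight $1$ into pieces in which many cells carry a constant spin.

**Proposition 4.7.** *For large $L$ and $z\in\mathcal Z$ with $|z|=1$,*
$$\bigl|Z_L^{\rm per}(z)-\Gamma Z^+[1]-z^{L^d}\,\overline{\Gamma Z^+[1]}\bigr|\le e^{-cL}|\Gamma Z^+[1]|.$$

*Proof.* Consider the linear functional
$$\mathcal E[W]=Z_L[W]-\Gamma Z^+[W]-\bar\Gamma Z^-[W].$$
Flipping all spins gives
$$Z^-[W^*]=z^{L^d}\overline{Z^+[W]},\qquad|\mathcal E[W^*]|=|\mathcal E[W]|.\tag{4.9}$$
So we have to bound $\mathcal E[1]$.

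*Decomposition.* Fix cells $Q_1,\dots,Q_n$, where now $n=\lfloor\gamma L\rfloor$ and $\gamma$ is small. Let $q$ be the number of vertices in a cell. With $\alpha_0$ from Lemma 3.1, put $p=\alpha_0(1-\rho)2^{-q}$.

Suppose that $W=W^*$ is a weight on $Q_1\cup\dots\cup Q_{j-1}$ such that $W\prod_{i<j}J_{Q_i}$ is stable. Put
$$P_+=\frac{Z^+[W\pi_{Q_j}]}{Z^+[W]},\qquad P_-=\frac{Z^+[W\pi^*_{Q_j}]}{Z^+[W]}.$$
By (3.1), $|P_+|\ge2^{-q}$. Corollary 4.4, applied to $W(\pi_{Q_j}+\pi_{Q_j}^*)$, gives $|P_-|\le\rho|P_+|$. Hence the real-linear equation $\alpha P_++\bar\alpha P_-=p$ has a solution with $0<|\alpha|\le\alpha_0$.

Split $W$ into $WM_\alpha$ and $W(1-M_\alpha)$, with $M_\alpha$ as in Lemma 3.1(2) for $H=Q_j$. Both pieces satisfy the hypothesis on $W$ for the next index. They carry the fractions $p$ and $1-p$ of $Z^+[W]$.

Starting from $W=1$, we obtain
$$
1=\sum_{I\subset\{1,\dots,n\}}W_I,\qquad Z^+[W_I]=p^{|I|}(1-p)^{n-|I|}Z^+[1].\tag{4.10}
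$$
Each $W_I=W_I^*$ is admissible, and vanishes unless the spin is constant on each $Q_j$ with $j\in I$.

*Terms with $k=|I|\ge pn/2$.* Expand $W_I$ over the $2^k$ sign patterns of these cells. By (4.9) it suffices to treat patterns with at least $k/2$ plus cells.

On the support of $W_I$ we have $\pi^*_{Q_j}=1-\pi_{Q_j}$ for $j\in I$. So each such pattern is a signed sum of at most $2^k$ weights $W'=W_I\prod_{j\in I'}\pi_{Q_j}$, with $I'\subset I$ and $|I'|\ge k/2$. Pinning one vertex pins a whole cell of $I$, so (4.8) gives $|Z^+[W']|\le(1-\rho)^{-k}|Z^+[W_I]|$. By Lemma 4.6,
$$
|\mathcal E[W_I]|\le CL^d\Bigl(\frac4{1-\rho}\Bigr)^k\bigl(\varepsilon^{k/2}+e^{-cL}\bigr)|\Gamma Z^+[W_I]|.
$$
By the choice of $\varepsilon$, and for small $\gamma$, the prefactor is exponentially small in $L$.

*The other terms.* Let $S$ be a union of $\lceil\sqrt L\rceil$ cells. By (3.1), Lemma 4.6 and (4.8),
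$$|Z_L[W_I]|\le2^{|S|}|Z_L[W_I\pi_S]|\le2^{|S|+1}|\Gamma Z^+[W_I\pi_S]|\le e^{C\sqrt L}|\Gamma Z^+[W_I]|.$$
Also $|Z^-[W_I]|=|Z^+[W_I]|$ by (4.9). The binomial weights in (4.10) with $|I|<pn/2$ add up to at most $e^{-pn/8}$. Summing over $I$ completes the proof. ∎

## 5. Proofs of main results

*Proof of Theorem A.* Part (1) is Corollary 4.4 with $W=1$.

For part (2), take $o=0$. By continuity we may assume that all fugacities have modulus less than one. View $\mathbf z1_{\Lambda_N}$ and $\mathbf z1_{\Lambda_{N+1}}$ on the torus of side $L=100N$. Both vanish on at least $cN$ cells outside $\Lambda_N$, so Proposition 4.5 gives
$$|R_0(\mathbf z1_{\Lambda_{N+1}})-R_0(\mathbf z1_{\Lambda_N})|\le Ce^{-cN}.\tag{5.1}$$
Summing over radii at least $N$, for $\mathbf z$ and for $\mathbf z'$, proves the first assertion. The second follows from (4.8) and
$$\langle\sigma_o;\sigma_v\rangle_{\mathbf z}=2\langle\pi_v\rangle_{\mathbf z}\bigl(\langle\sigma_o\rangle_{\mathbf z'}-\langle\sigma_o\rangle_{\mathbf z}\bigr),$$
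where $\mathbf z'$ is $\mathbf z$ with $z_v$ set to zero.

Uniform convergence in part (3) follows from (5.1), and the lower bound from $|R_0|\le\rho$. For smoothness, put $m_N(\theta)=\langle\sigma_0\rangle_{e^{i\theta}1_{\Lambda_N}}$. By (4.8), moments of any fixed number of spins are bounded uniformly in $N$ and $\theta\in\mathcal I$. The $j$-th derivative of $m_N$ is a sum of $|\Lambda_N|^j$ cumulants, so it is at most $C_jN^{dj}$.

Apply the interpolation inequality
$$\|g^{(j)}\|_\infty\le C_j\bigl(\|g\|_\infty+\|g\|_\infty^{1/2}\|g^{(2j)}\|_\infty^{1/2}\bigr)$$
on $\mathcal I$ to $g=m_{N+1}-m_N$. By (5.1), every derivative of $m_N$ converges uniformly. ∎

*Proof of Theorem B.* By Proposition 4.7 it remains to show that
$$\Gamma Z^+[1]=\zeta(z)^{L^d}\bigl(1+O(e^{-cL})\bigr)\qquad\text{for }z\in\mathcal Z.\tag{5.2}$$
By continuity we may assume $|z|<1$. Let $S$ be the union of all cells, and put
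$$\Phi(z)=\frac{Z_L[\pi_S]\,Z^+[1]}{Z^+[\pi_S]}.$$
Then $\Phi(0)=1$, and $\Phi=\Gamma Z^+[1](1+O(e^{-cL}))$ by Lemma 4.6. With $n_o=R_o/(1+R_o)$ computed on the torus,
$$
\frac{z\Phi'(z)}{\Phi(z)}=\sum_{o\in\mathbb T_L}\Bigl[n_o(z1_{\mathbb T_L\setminus S})+n_o(z1_\Lambda)-n_o(z1_{\Lambda\setminus S})\Bigr].
$$

In each term we may restrict the fugacities to $\Lambda_N(o)$, at a cost of $O(e^{-cL})$. For the last two terms this is Theorem A. For the first it is Proposition 4.5, since at least $cL$ cells lie outside $\Lambda_N(o)$.

After the restriction, the last two terms cancel if $\Lambda_N(o)$ misses $\Delta$. Otherwise $\Lambda_N(o)\subset\Lambda$, and the first and third cancel. In both cases the remaining term is $(1-m(z))/2+O(e^{-cL})$. Hence
$$z\,\frac{d}{dz}\bigl(\log\Phi-L^d\log\zeta\bigr)=O(e^{-cL}).$$
By the Schwarz lemma on $|z|<\frac12$, the right side is in fact $O(|z|e^{-cL})$. Integration along the radius gives (5.2). ∎

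*Proof of Theorem C.* By spin-flip symmetry, the function
$$G(\theta)=\frac{e^{-iL^d\theta/2}Z_L^{\rm per}(e^{i\theta})}{2|\zeta(e^{i\theta})|^{L^d}}$$
is real. By Theorem B,
$$G(\theta)=\cos\bigl(\pi L^d\nu(\theta)\bigr)+O(e^{-cL})\quad\text{on }\mathcal I.$$
Since $\nu'\ge c$, every zero is exponentially close to a solution of (2.1), and $G$ changes sign exponentially close to every solution.

Suppose that two zeros $\theta',\theta''$, counted with multiplicity, are exponentially close to the same solution $\theta_0$. By the Lee–Yang theorem,
$$|Z_L^{\rm per}(e^{i\theta})|=\prod_k\Bigl|2\sin\frac{\theta-\theta_k}2\Bigr|.$$
Put $s=L^{-2d}$. The interval $[\theta_0+s,\theta_0+3s]$ contains no zero, and by the product formula the function
$$\psi(\theta)=\log\frac{|Z_L^{\rm per}(e^{i\theta})|}{|\theta-\theta'|\,|\theta-\theta''|}$$
is concave on it.

On this interval $L^d\log|\zeta|$ varies by $o(1)$. Moreover, for $j=1,2,3$,
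$$|G(\theta_0+js)|=(1+o(1))\,\pi L^d\nu'(\theta_0)\,js.$$
Hence $\psi(\theta_0+js)=\text{const}-\log j+o(1)$. The second difference is $\log\frac43+o(1)>0$, which contradicts concavity.

This proves the correspondence between zeros and solutions. It follows that $\mu_L$ converges to $\nu'(\theta)\,d\theta$ in the interior of $\mathcal I$. Part (1) follows from $\nu(0)=0$ and $\nu(2\pi)=1$. Part (3) follows by letting $\kappa$ increase to $1-(\beta_c-\beta)/c_*$.

For part (2), let $\kappa\uparrow1$. It only remains to exclude an atom at $z=1$. For real $r\in(0,1)$, the magnetization per site on the torus equals
$$\int\frac{1-r^2}{|u-r|^2}\,\mu_L(du),$$
and it is at most one. So every limit point $\mu$ of $(\mu_L)$ satisfies $\mu(\{1\})\le(1-r)/(1+r)$. Letting $r\uparrow1$ gives $\mu(\{1\})=0$. ∎
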